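\documentclass[a4paper,12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}

\title{{\bf Definable Inapproximability at Linear Width: \\
Vertex Cover and Graph Colouring}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\FPC}{\mathrm{FPC}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PE}{\widetilde{\mathbb{E}}}
\newcommand{\Cequiv}[1]{\equiv_{C^{#1}}}
\newcommand{\vcd}{\mathrm{vcd}}
\newcommand{\isd}{\mathrm{isd}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\core}{\mathrm{core}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}

\begin{document}

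\maketitle

\begin{abstract}
Atserias and Dawar proved that fixed-point logic with counting cannot
approximate minimum vertex cover within a factor of~$1.36$, by a lower
bound of~$n^{\Omega(1)}$ on the number of variables needed in
first-order logic with counting. We make both parameters optimal: every
factor below~$2$ needs~$\Omega(n)$ variables, whereas two variables are
known to suffice for the factor~$2$. More strongly, $\Omega(n)$
variables are needed to separate the graphs that have a homomorphism to
a fixed odd cycle from those that have no independent set of
density~$\delta$, for any~$\delta>0$, even on graphs of bounded degree.
The same graphs show that the sum-of-squares hierarchy needs linear
degree to beat the factor~$2$, or to tell $3$-colourable graphs from
graphs of large constant chromatic number. The proof is a linear-size
reduction from linear equations on a high-dimensional expander. It uses
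neither the PCP theorem nor parallel repetition.
\end{abstract}

\section{Introduction}

The endpoints of a maximal matching form a vertex cover of at most twice
the minimum size, and for half a century it was open whether an
efficient algorithm can guarantee a smaller constant. Approximation was
shown to be $\NP$-hard below~$7/6$ by H{\aa}stad~\cite{Has},
below~$1.36$ by Dinur and Safra~\cite{DS}, and below~$\sqrt2$ in a line
of work completed by Khot, Minzer and Safra~\cite{KMS}. Khot and
Regev~\cite{KR} reached~$2$ under the Unique Games Conjecture. In
September 2026, preprints of OpenAI gave a proof of that
conjecture~\cite{OUG}, a direct proof of the threshold~$2$~\cite{OVC},
and a proof that it is $\NP$-hard to tell $3$-colourable graphs from
graphs with no independent set of density~$\delta$~\cite{OCol}.

Atserias and Dawar~\cite{AD} began an unconditional counterpart of this
theory. Here the resource is the number~$k$ of variables that
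first-order logic with counting needs in order to separate instances of
size~$n$ with a good optimum from those with a bad one. If~$k$ is
unbounded, then no approximation is definable in fixed-point logic with
counting,~$\FPC$. The growth of~$k$ carries finer information. Since~$n$
variables determine a structure of size~$n$, a linear lower bound is the
strongest possible, and it plays the role that an exponential lower
bound plays for running time. For \textsc{Max 3XOR} and \textsc{Max
3SAT}, the bounds in~\cite{AD} are linear and the ratios are optimal.
For vertex cover there is a trade-off. Ratios below~$7/6$
need~$\Omega(n)$ variables, ratios below~$1.36$ need~$n^{\Omega(1)}$,
and ratios below~$2$ need more than two, while two variables achieve the
ratio~$2$. That paper closes by asking whether ratios beyond~$\sqrt2$,
and up to~$2-\epsilon$, need an unbounded number of variables.

Subsequent work has gone part of the way. Tucker-Foltz~\cite{TF} proved
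undefinability gaps for unique games. Dawar and Moln\'ar~\cite{DM}
established an $\FPC$ version of the $2$-to-$2$ games theorem with
perfect completeness. This yields the ratio~$\sqrt2$, and shows
that~$\FPC$ does not separate $3$-colourable graphs from graphs of any
given chromatic number. One could try to go further by making the new
reductions definable. But these increase the size polynomially. The one
in~\cite{OVC}, for example, turns~$M$ constraints into more
than~$M^{\binom d2}$ vertices for a large constant~$d$, so a lower bound
carried through it is only a small power of~$n$. At linear width, the
best ratio we know of is still~$7/6$. The situation for the
sum-of-squares hierarchy is similar: Schoenebeck~\cite{Sch}
obtained~$7/6$ at linear degree, and Tulsiani~\cite{Tul} obtained~$1.36$
at degree~$n^{\Omega(1)}$. For approximate colouring, linear lower
bounds are known against consistency algorithms~\cite{ADa,CZ,CGP}, but
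we know of none against counting logic or sums of squares.

We show that there is no trade-off. For all~$0<\alpha\le\alpha'<1$
with~$\alpha'<2\alpha$, it takes $\Omega(n)$ variables to separate the
graphs with a vertex cover of density at most~$\alpha$ from those with
none of density at most~$\alpha'$ (Theorem~\ref{thm:vc}). This answers
the question of~\cite{AD}, and it complements the two-variable upper
bound, which applies whenever~$\alpha'\ge2\alpha$. The result follows
from a stronger one. For every odd cycle and every~$\delta>0$ there are
two graphs of bounded degree on~$n$ vertices that agree on all sentences
with~$\Omega(n)$ variables, such that one has a homomorphism to the
cycle and the other has no independent set of size~$\delta n$
(Theorem~\ref{thm:col}). In particular, approximate graph colouring
needs linearly many variables. We obtain linear bounds as well for
vertex cover in $h$-uniform hypergraphs at every ratio below~$h$, for
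directed feedback vertex set at every constant ratio
(Theorem~\ref{thm:hyper}), and for the sum-of-squares degree of vertex
cover and colouring (Theorem~\ref{thm:sos}). By contrast, unique games,
the traditional source of hardness at the ratio~$2$, admit a
subexponential algorithm~\cite{ABS}.

As in~\cite{AD}, and before it in~\cite{CFI,ABD}, we compare a locally
satisfiable system of linear equations with its homogeneous companion.
We place the equations on a high-dimensional expander of bounded degree,
a coset complex of the kind studied by Ershov and
Jaikin-Zapirain~\cite{EJ} and by Kaufman and Oppenheim~\cite{KO}. Each
equation lies in~$d$ cells of bounded size, and any one of these cells
can be exchanged while the others stay fixed. A vertex of our graph is a
function from local solutions to the circle, formed as a weighted sum of
one random table for each of the~$d$ cells. Two vertices are adjacent if
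they are nearly antipodal. Evaluation at a global solution then maps the
graph to a long odd cycle.

For the converse, we turn a large independent set into an odd Lipschitz
function, and read short lists of compatible labels off its gradient.
This plan is taken from~\cite{OVC}. The analytic fact that we need is a
variant of Austin's junta theorem~\cite{Aus}. To the best of our
knowledge, weighted sums of circle-valued tables and Austin's theorem
also underlie~\cite{OCol}, and we claim no priority for these devices.
The difficulty peculiar to linear size is that every bounded part of the
system is satisfiable. A decoding that first fixes some of the cells, in
the way that~\cite{OVC} fixes most of its coordinates, therefore reaches
no contradiction. We avoid this in two steps. We draw the weights of the
tables from a steep geometric distribution, which forces one and the
same label to survive the removal of each of the~$d$ cells
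(Claim~\ref{cl:survive}). The expansion of the complex then turns such
labels into short lists that depend on one variable only
(Lemma~\ref{lem:lists}).

\section{Preliminaries}

We write~$[n]=\{1,\ldots,n\}$. The circle is~$\TT=\RR/\ZZ$,
and~$|\theta|$ is the distance from~$\theta\in\TT$ to~$0$. For a
graph~$G$, the densities of a smallest vertex cover and of a largest
independent set are~$\vcd(G)$ and~$\isd(G)=1-\vcd(G)$. The cycle of odd
length~$l$ is denoted by~$O_l$.

\subsection{Logics and games}

The logic~$C^k$ consists of the first-order formulas with counting
quantifiers that use at most~$k$ variables. We write~$G\Cequiv{k}H$ if
the finite structures~$G$ and~$H$ satisfy the same sentences of~$C^k$.
By a theorem of Hella~\cite{Hel}, this holds exactly when Duplicator can
play the following game forever. There are~$k$ pairs of pebbles. In each
round Spoiler lifts a pair, Duplicator names a bijection from~$G$
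to~$H$, and Spoiler puts the pair on an element and its image. The
pebbled pairs must always form a partial isomorphism. The
relation~$\Cequiv{k}$ is preserved by disjoint unions, since Duplicator
can play in each part separately.

Following~\cite{AD}, for a function~$k=k(n)$ we call two
classes~$\mathscr C$ and~$\mathscr D$ \emph{$C^k$-separable} if, for
every~$n$, no member of~$\mathscr C$ with at most~$n$ elements is
$\Cequiv{k(n)}$-equivalent to a member of~$\mathscr D$. Each sentence,
and each closed numerical term, of~$\FPC$ is invariant
under~$\Cequiv{k}$ for some constant~$k$; see~\cite{Ott}.

\subsection{Functions on the torus}

Let~$\Sigma$ be a finite set. We give~$\TT^\Sigma$ the uniform
probability measure and the metric~$\max_a|\xi(a)-\xi'(a)|$. A
real function~$g$ on it has Fourier coefficients~$\hat g(\alpha)$
for~$\alpha\in\ZZ^\Sigma$, and we put~$|\alpha|=\sum_a|\alpha_a|$.
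Let~$T$ be the operator that multiplies~$\hat g(\alpha)$
by~$3^{-|\alpha|}$. We include the short proof of a standard
hypercontractive inequality.

\begin{lemma}\label{lem:hyper}
Every bounded measurable~$g:\TT^\Sigma\to\RR$
satisfies~$\|Tg\|_2\le\|g\|_{4/3}$.
\end{lemma}

\begin{proof}
As~$T$ is self-adjoint, it is enough to show~$\|Tg\|_4\le\|g\|_2$ for
real~$g\in L^2$. In one dimension write~$g=a+g_0$, where~$a$ is the
mean, and let~$s=\|g_0\|_2$. By Cauchy--Schwarz,
$\|Tg_0\|_\infty\le(2\sum_{j\ge1}9^{-j})^{1/2}s=s/2$. Since~$Tg_0$ has
mean zero,
\[
\EE(a+Tg_0)^4\le a^4+\tfrac32a^2s^2+\tfrac12|a|s^3+\tfrac1{16}s^4
\le(a^2+s^2)^2 .
\]
The general case follows one coordinate at a time, by Minkowski's
integral inequality.
\end{proof}

We divide the variance of~$g$ among the coordinates. The \emph{share}
of~$a\in\Sigma$ is
\[
w_a(g)=\sum_{\alpha:\,\alpha_a\ne0}\frac{|\hat g(\alpha)|^2}{|\supp(\alpha)|}.
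\]
Recall that a Lipschitz function is differentiable almost everywhere,
and that its partial derivative~$\partial_ag$ has Fourier
coefficients~$2\pi\mathrm{i}\alpha_a\hat g(\alpha)$. The second part of
the next lemma adapts the arguments of Friedgut~\cite{Fri} and
Austin~\cite{Aus}.

\begin{lemma}\label{lem:share}
For all~$L\ge1$ and~$0<\tau\le1$ there is~$c_0=c_0(L,\tau)\in(0,1]$ such
that the following hold for every finite~$\Sigma$ and all
measurable~$g,g':\TT^\Sigma\to[-1,1]$:
\begin{enumerate}\itemsep=0pt
\item $\sum_aw_a(g)\le1$ and~$\sum_a|w_a(g)-w_a(g')|\le2\|g-g'\|_\infty$;
\item if~$g$ is $L$-Lipschitz with mean zero,
then~$\sum_aw_a(g)\|\partial_ag\|_1\ge c_0(\|g\|_2^2-\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The shares add up to the variance. Moreover,
\[
\sum_a|w_a(g)-w_a(g')|
\le\sum_\alpha\bigl||\hat g(\alpha)|^2-|\hat g'(\alpha)|^2\bigr|
\le\|g-g'\|_2(\|g\|_2+\|g'\|_2).
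\]
This gives~1. For~2 we may assume~$\|g\|_2^2>\tau$, and it suffices to
find one~$a$ with $w_a(g)\|\partial_ag\|_1\ge c_0$. The Lipschitz
condition gives~$\sum_a|\partial_ag|\le L$ almost everywhere.
Since~$|\alpha|\le\sum_a\alpha_a^2$, Parseval's identity
gives~$\sum_\alpha|\alpha||\hat g(\alpha)|^2\le L^2$. So,
for~$R=2L^2/\tau$, the frequencies with~$0<|\alpha|\le R$ carry weight
at least~$\tau/2$. Put~$v_a=\|T\partial_ag\|_2$. It follows that
\[
\sum_av_a^2\ge9^{-R}\tau/2 .
\]
By Lemma~\ref{lem:hyper} we have~$v_a^{4/3}\le
L^{1/3}\|\partial_ag\|_1$, and hence~$\sum_av_a^{4/3}\le L^{4/3}$. Thus
some~$a$ has~$v_a^{2/3}\ge\rho:=9^{-R}\tau/(2L^{4/3})$.
Also~$v_a^2\le5w_a(g)$, because
\[
4\pi^2\alpha_a^2\,|\supp(\alpha)|\,9^{-|\alpha|}
\le4\pi^2|\alpha|^39^{-|\alpha|}\le4\pi^2/9<5 .
\]
Therefore~$w_a(g)\|\partial_ag\|_1\ge v_a^{10/3}/(5L^{1/3})
\ge\rho^5/(5L^{1/3})=:c_0$.
\end{proof}

\section{The Initial Gap}\label{sec:initial}

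In this section we build a system of linear equations that is
satisfiable on all sets of up to a constant fraction of the variables,
but is far from satisfiable, even if each variable may take a list of
values. We first describe the space on which the system lives.

\subsection{Coset complexes}

Fix an integer~$d\ge3$ and a prime~$q\ge32d^3$, and put
\[
D=q^{d(d-1)/2},\qquad\lambda=\sqrt{8d^3/q}.
\]
For~$s\ge d$, consider $d\times d$ matrices over~$\FF_q[z]/(z^s)$, with
indices read modulo~$d$. For~$i\ne j$, let~$e_{ij}(a)$ be the identity
matrix with the additional entry~$a$ in position~$(i,j)$. Define the
groups
\[
X_j=\{e_{j,j+1}(az):a\in\FF_q\},\qquad
\Gamma=\langle X_1,\ldots,X_d\rangle,\qquad
\Gamma_i=\langle X_j:j\ne i\rangle .
\]
The group~$\Gamma_d$ consists of the upper unitriangular matrices whose
$(i,j)$ entry lies in~$\FF_qz^{j-i}$ for all~$i<j$. The other~$\Gamma_i$
arise from it by shifting the indices cyclically. So all of them have
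order~$D$, whatever the value of~$s$.

On the other hand,~$|\Gamma|$ tends to infinity with~$s$. Indeed,
$\Gamma$ contains~$e_{23}(z)$ and~$e_{32}(z^{d-1})$, and taking
commutators with these two in turn leads from~$e_{12}(z^t)$
to~$e_{12}(z^{t+d})$. When~$s$ increases by one,~$|\Gamma|$ grows by a
factor of at most~$q^{d^2}$, as reduction modulo~$z^s$ shows.

We call the elements of~$\Gamma$ \emph{chambers}. A \emph{$j$-panel} is
a left coset of~$X_j$, and a \emph{cell of type~$i$} is a left coset
of~$\Gamma_i$. Cells of different types count as different. Let~$U_i$ be
the set of cells of type~$i$; it has~$m=|\Gamma|/D$ elements. The cell
of type~$i$ that contains the chamber~$\sigma$ is written~$\sigma_i$.
Note that if~$\sigma$ and~$\sigma'$ lie in a common $j$-panel,
then~$\sigma_i=\sigma'_i$ for all~$i\ne j$.

For~$J\subseteq[d]$, let~$P_J$ be the orthogonal projection
on~$\RR^\Gamma$ that averages over the left cosets of~$\langle X_j:j\in
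J\rangle$, and write~$P_j$ for~$P_{\{j\}}$. We derive the expansion that
we need by the method of angles between subspaces~\cite{DJ,EJ}.

\begin{lemma}\label{lem:mix}
If~$R_J$ is the product of the~$P_j$ with~$j\in J$, in any order,
then $\|R_J-P_J\|\le\lambda$. Moreover,
$\|P_{[d]\setminus\{1\}}P_{[d]\setminus\{2\}}-P_{[d]}\|\le\lambda$.
\end{lemma}

\begin{proof}
Put~$\rho=q^{-1/2}$. We first check that, for~$i\ne j$,
\begin{equation}\label{eq:angle}
\|P_iP_j-P_{\{i,j\}}\|\le\rho .
\end{equation}
If~$j\ne i\pm1$, then~$X_i$ and~$X_j$ commute and the norm is zero.
Otherwise they generate a copy of the group of $3\times3$ unitriangular
matrices over~$\FF_q$. Say~$j=i+1$. An element with entries~$a,b,c$ in
positions~$(1,2),(2,3),(1,3)$ has its $i$-panel determined by~$(b,c)$
and its $j$-panel by~$(a,c-ab)$. So within each coset of this group the
panels meet as the points and the non-vertical lines of~$\FF_q^2$ do.
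Two distinct points lie on one such line if their first coordinates
differ, and on none otherwise. Hence the incidence matrix has singular
values~$q$ (once),~$\sqrt q$ and~$0$. Dividing by~$q$
gives~\eqref{eq:angle}.

Let~$Q_j=1-P_j$. Any two orthogonal projections satisfy~$\|P+P'\|\le
1+\|PP'\|$. Applying this on the orthogonal complement of the range
of~$P_{\{i,j\}}$, we see that the non-zero eigenvalues of~$Q_i+Q_j$ are
at least~$1-\rho$. Thus $(Q_i+Q_j)^2\succeq(1-\rho)(Q_i+Q_j)$, that is,
$Q_iQ_j+Q_jQ_i\succeq-\rho(Q_i+Q_j)$. Summing over pairs shows
that~$Q=\sum_{j\in J}Q_j$ satisfies~$Q^2\succeq(1-d\rho)Q\succeq Q/2$.
The kernel of~$Q$ is the range of~$P_J$, so~$1-P_J\preceq2Q$.

By~\eqref{eq:angle}, exchanging two adjacent factors changes~$R_J$ by at
most~$2\rho$ in norm. Moving~$P_j$ to the front
gives~$\|Q_jR_J\|\le2d\rho$ for~$j\in J$. Since~$P_JR_J=P_J$, we get
\[
\|(R_J-P_J)f\|^2=\|(1-P_J)R_Jf\|^2\le2\sum_{j\in J}\|Q_jR_Jf\|^2
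\le\lambda^2\|f\|^2 .
\]
For the last assertion, multiply~$P_d\cdots P_2P_1-P_{[d]}$
by~$P_{[d]\setminus\{1\}}$ on the left and by~$P_{[d]\setminus\{2\}}$ on
the right.
\end{proof}

The next lemma is in the spirit of the Loomis--Whitney inequality.
Suppose that each panel in a cell proposes a short list of values. Then
one short list for the whole cell captures, at most chambers, all the
values that are proposed in every direction.

\begin{lemma}\label{lem:lists}
Let~$e\in[d]$, $\ell\ge1$ and~$0<\beta\le1$. Put~$\kappa=\beta/(d\ell)$
and assume~$\lambda\le\kappa^d/2$. For each~$j\ne e$ and each
chamber~$\sigma$, let~$M_j(\sigma)$ be a set of size at most~$\ell$ that
depends only on the $j$-panel of~$\sigma$. Then there are sets~$M(u)$,
for~$u\in U_e$, of size at most~$2\ell\kappa^{-d}$, such that
\[
\bigcap_{j\ne e}M_j(\sigma)\subseteq M(\sigma_e)
\]
for all but at most a fraction~$\beta$ of the chambers~$\sigma$.
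\end{lemma}

\begin{proof}
Fix~$u\in U_e$ and let~$J=[d]\setminus\{e\}$. For each value~$x$, start
with the set~$B_x$ of those~$\sigma\in u$ for which~$x\in M_j(\sigma)$
for all~$j\in J$. As long as some $j$-panel, with~$j\in J$, meets
some~$B_x$ in at least one but fewer than~$\kappa q$ chambers, delete
those chambers from~$B_x$. Each pair of a panel and a value is used at
most once, and only if the value is in the list of the panel. There are
at most~$dD/q$ panels to consider in~$u$, so there are at
most~$(dD/q)\ell\kappa q=\beta D$ deletions. Let~$M(u)$ be the set of
the~$x$ for which~$B_x$ is non-empty at the end. The inclusion holds at
every chamber that was never deleted from any set.

Let~$x\in M(u)$ and let~$f$ be the indicator function of the
final~$B_x$. Then~$P_jf\ge\kappa f$ pointwise for every~$j\in J$, and
so~$R_Jf\ge\kappa^df$. By Lemma~\ref{lem:mix},
\[
\kappa^d|B_x|\le\langle f,R_Jf\rangle\le|B_x|^2/D+\lambda|B_x| .
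\]
Hence~$|B_x|\ge\kappa^dD/2$. As~$\sum_x|B_x|\le\ell D$, the bound
on~$|M(u)|$ follows.
\end{proof}

\subsection{Systems of equations}

Let~$U=U_1\cup U_2$, and regard each chamber~$\sigma$ as an edge
joining~$\sigma_1$ and~$\sigma_2$. This is a $D$-regular bipartite
multigraph. Put~$r=\lceil4\lambda D\rceil$. By the last assertion of
Lemma~\ref{lem:mix}, the number of edges between~$S_1\subseteq U_1$
and~$S_2\subseteq U_2$ is at most $D|S_1||S_2|/m+\lambda
D\sqrt{|S_1||S_2|}$. Consequently,
\begin{equation}\label{eq:sparse}
\text{every $S\subseteq U$ with $|S|\le2\lambda m$ spans at most
$r|S|/4$ edges.}
\end{equation}

Let~$\FF$ be a finite field of characteristic two with~$|\FF|\ge2D$.
Choose elements~$\omega_\sigma\in\FF$ greedily so that distinct edges
with a common endpoint get distinct elements. Let~$\Lambda$ be the space
of polynomials over~$\FF$ of degree less than~$r$.
For~$b\in\FF^\Gamma$, the system~$I(b)$ has a $\Lambda$-valued
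variable~$x_u$ for each~$u\in U$, and for each chamber~$\sigma$ the
equation
\[
x_{\sigma_1}(\omega_\sigma)+x_{\sigma_2}(\omega_\sigma)=b_\sigma .
\]
A \emph{solution on~$S\subseteq U$} is a map~$S\to\Lambda$ that
satisfies the equations of all edges inside~$S$.

Call~$S$ \emph{small} if~$|S|\le\lambda m$, and \emph{closed} if every
element of~$U\setminus S$ has at most~$r/2$ edges into~$S$.
Intersections of closed sets are closed, so each~$S$ has a least closed
superset~$\cl(S)$. A solution on a small set~$S$ is \emph{safe} if it
extends to a solution on~$\cl(S)$. In particular, the empty map is safe.

\begin{lemma}\label{lem:safe}
For every~$b$ and all small sets~$S\subseteq S'$, restriction maps the
safe solutions on~$S'$ onto the safe solutions on~$S$.
\end{lemma}

\begin{proof}
Restrictions of safe solutions are safe, since~$\cl(S)\subseteq\cl(S')$.
For surjectivity we may assume~$S'\ne\emptyset$. The closure of~$S'$ is
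obtained by repeatedly adding a cell with more than~$r/2$ edges into the
current set. After~$|S'|$ additions we would have~$2|S'|$ cells spanning
more than~$r|S'|/2$ edges, contrary to~\eqref{eq:sparse}.
So~$|\cl(S')|\le2\lambda m$.

By~\eqref{eq:sparse}, every non-empty subset of~$\cl(S')\setminus\cl(S)$
contains a cell with at most~$r/2$ edges into that subset. We can
therefore order~$\cl(S')\setminus\cl(S)$ so that each cell has at
most~$r/2$ edges to earlier ones. It also has at most~$r/2$ edges into
the closed set~$\cl(S)$. Now extend a given solution on~$\cl(S)$ in this
order. At each step we need a polynomial in~$\Lambda$ with prescribed
values at no more than~$r$ distinct points, and interpolation provides
one.
\end{proof}

\begin{lemma}\label{lem:random}
Let~$\ell'\ge1$ be an integer and~$0<\beta\le1$. Assume~$r\ell'\le\beta
D/4$ and~$|\FF|>2^{2/\beta}(\ell')^4$. Then there is~$b\in\FF^\Gamma$
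such that, for all lists~$M(u)\subseteq\Lambda$ of size at most~$\ell'$,
the equation of~$\sigma$ has a solution in~$M(\sigma_1)\times
M(\sigma_2)$ for less than a fraction~$\beta$ of the chambers~$\sigma$.
\end{lemma}

\begin{proof}
It is enough to consider non-empty lists, and there are at most
$|\FF|^{2mr\ell'}\le|\FF|^{\beta mD/2}$ ways to choose them. Fix one,
and pick~$b$ uniformly. Each of the~$mD$ equations has a solution in the
lists with probability at most~$(\ell')^2/|\FF|$, independently of the
others. By a union bound over the lists and the sets of equations, $b$
fails with probability at most
\[
|\FF|^{\beta mD/2}\cdot2^{mD}\cdot\bigl((\ell')^2/|\FF|\bigr)^{\beta mD}
=\bigl(2(\ell')^{2\beta}|\FF|^{-\beta/2}\bigr)^{mD}<1. \qedhere
\]
\end{proof}

\section{The Circle Reduction}\label{sec:circle}

We now turn~$I(b)$ into a directed graph~$G(b)$. Fix an integer~$h\ge2$
and reals~$0<\eta\le1/h^2$ and~$0<\delta<1$. An
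\emph{$(h,\eta)$-winding} of a directed graph is a map~$\chi$ from its
vertices to~$\TT$ such that
\[
|\chi(v')-\chi(v)-1/h|<\eta\quad\text{for every arc }(v,v').
\]
We shall see that~$G(0)$ has such a winding, while for a suitable~$b$
every set of density~$\delta$ in~$G(b)$ contains a closed walk of
length~$h$. Vertex cover and colouring need only the case~$h=2$.

\subsection{Construction}

We choose the constants in the following order.
\begin{enumerate}\itemsep=2pt
\item Put~$L=4/\eta$ and~$\tau=\delta/(16h^2)$. Take~$c_0=c_0(L,\tau)$
from Lemma~\ref{lem:share}, and put~$c=c_0\tau/(2L)$.
\item Put~$N=\lceil6L/c\rceil$ and~$K=\lceil2/c^2\rceil$. Let~$\mu$ be
the distribution on~$\{0,\ldots,N\}$ with~$\mu(i)$ proportional
to~$K^{-i}$.
\item For~$t\in\{0,\ldots,N\}^d$, call the index~$i$ \emph{full}
if~$t_i=N$, and call~$t$ \emph{rich} if it has at least~$N$ full
indices. Choose~$d\ge3$ so large that~$t\sim\mu^d$ is rich with
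probability at least~$1-\tau$.
\item Put~$\ell=\lceil2(N+1)^d/c\rceil$, $\beta=c/2$,
$\kappa=\beta/(d\ell)$ and~$\ell'=\lceil2\ell\kappa^{-d}\rceil$.
\item Choose the prime~$q\ge32d^3$ so large that~$\lambda\le\kappa^d/2$
and~$r\ell'\le\beta D/4$. This is possible because~$\lambda$ and~$r/D$
tend to~$0$ as~$q$ grows. Then choose~$\FF$ with~$|\FF|\ge2D$
and~$|\FF|>2^{2/\beta}(\ell')^4$.
\end{enumerate}
Only the parameter~$s$, and with it~$m$, is left to grow.
Put~$D^*=2dD(dq)^N$, and assume that~$s$ is large enough
for~$D^*\le\lambda m$.

For a cell~$u$ of any type,
let~$W(u)=\{\sigma_1,\sigma_2:\sigma\in u\}\subseteq U$. This set has
at most~$2D$ elements. A \emph{label} of~$u$ is a solution of~$I(b)$
on~$W(u)$, and~$\Sigma_u$ is the set of labels. By Lemma~\ref{lem:safe},
the equations inside~$W(u)$ are solvable for every right-hand side, so
they are linearly independent. Since~$\Gamma$ acts on the complex by left
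translation, transitively on the cells of each type, it follows
that~$|\Sigma_u|$ is the same for all cells of a given type and all~$b$.

Given a chamber~$\sigma$, every label~$a$ of every one of the
cells~$\sigma_1,\ldots,\sigma_d$ has a \emph{core}
\[
\core_\sigma(a)=(a(\sigma_1),a(\sigma_2))\in\Lambda^2,
\]
which solves the equation of~$\sigma$. Let~$\Omega_\sigma$ be the set of
tuples~$(a_1,\ldots,a_d)\in\prod_i\Sigma_{\sigma_i}$ whose~$d$ cores are
equal. It is non-empty by Lemma~\ref{lem:safe}.

A \emph{point over~$\sigma$} is a pair~$p=(\sigma,f)$
with~$f:\Omega_\sigma\to\TT$. Its \emph{rotation} by~$\theta\in\TT$
is $p+\theta=(\sigma,f+\theta)$. We allow two kinds of step between
points.
\begin{itemize}\itemsep=2pt
\item An \emph{inner step} joins~$(\sigma,f)$ and~$(\sigma,f')$. It
costs~$\max_{a\in\Omega_\sigma}|f(a)-f'(a)|$.
\item A \emph{panel step} joins~$(\sigma,f)$ and~$(\sigma',f')$,
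provided that~$\sigma$ and~$\sigma'$ lie in a common $j$-panel and there
is one function~$f_0:\prod_{i\ne j}\Sigma_{\sigma_i}\to\TT$ such that
both~$f$ and~$f'$ are given by~$a\mapsto f_0((a_i)_{i\ne j})$. It
costs~$1/N$.
\end{itemize}
Let~$\dist(p,p')$ be the infimum of the total costs of finite paths
from~$p$ to~$p'$. This is a pseudometric, and rotations preserve it.

For~$t\in\{0,\ldots,N\}^d$ and a tuple~$\xi=(\xi_1,\ldots,\xi_d)$ of
\emph{tables}~$\xi_i:\Sigma_{\sigma_i}\to[0,1)$, define the point
\[
p(\sigma,t,\xi)=\Bigl(\sigma,\ (a_1,\ldots,a_d)\mapsto
\sum_{i=1}^d\frac{t_i}{N}\,\xi_i(a_i)\bmod1\Bigr).
\]
The vertices of~$G(b)$ are the tuples~$v=(\sigma,t,\xi,\iota)$ in which
all entries of the tables are multiples of~$1/(dN)$,
and~$\iota\in[K^{dN-t_1-\cdots-t_d}]$. We
write~$p(v)=p(\sigma,t,\xi)$. There is an arc from~$v$ to~$v'$ if, and
only if,
\[
\dist\bigl(p(v)+1/h,\ p(v')\bigr)<\eta .
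\]
The index~$\iota$ only supplies multiplicities. In a uniformly random
vertex,~$\sigma$ is uniform, $t$ has distribution~$\mu^d$, and the
entries of the tables are uniform, all independently.

The number of vertices over a chamber is bounded independently of~$s$,
so~$G(b)$ has~$\Theta(m)$ vertices. Say that~$\sigma'$ is
\emph{near}~$\sigma$ if it can be reached from~$\sigma$ by at most~$N$
moves within panels. At most~$(dq)^N$ chambers are near~$\sigma$, and a
path of cost less than~$\eta$ that starts over~$\sigma$ stays over such
chambers. In particular, the degrees of~$G(b)$ are bounded independently
of~$s$.

\begin{lemma}\label{lem:complete}
The directed graph~$G(0)$ has an $(h,\eta)$-winding.
\end{lemma}

\begin{proof}
When~$b=0$, each~$\Omega_\sigma$ contains the tuple~$0$ of zero labels.
Put~$\chi(\sigma,f)=f(0)$. An inner step changes~$\chi$ by at most its
cost, and a panel step does not change it. Hence
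$|\chi(p)-\chi(p')|\le\dist(p,p')$. Since~$\chi(p+1/h)=\chi(p)+1/h$, the
map~$v\mapsto\chi(p(v))$ is a winding.
\end{proof}

\subsection{Duplicator's strategy}

Let~$Z(\sigma)$ be the union of the sets~$W(\sigma'_i)$ over
all~$i\in[d]$ and all~$\sigma'$ near~$\sigma$. It has at most~$D^*$
elements.

\begin{lemma}\label{lem:game}
For every~$b$ and every positive integer~$k\le\lambda m/D^*$, we have
$G(b)\Cequiv{k}G(0)$.
\end{lemma}

\begin{proof}
Let~$x$ be a solution of~$I(b)$ on a set that contains~$Z(\sigma)$.
If~$u$ is a cell of a chamber near~$\sigma$, then~$a\mapsto a-x|_{W(u)}$
is a bijection from the labels of~$u$ for~$I(b)$ to its labels
for~$I(0)$, and these bijections preserve equality of cores.
Transporting functions and tables along them gives a bijection between
the points, and one between the vertices, of the two constructions over
each chamber near~$\sigma$. We call this the \emph{shift by~$x$}. It
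commutes with rotations and with~$v\mapsto p(v)$, and both it and its
inverse preserve steps and their costs. The arcs that leave a vertex
over~$\sigma$ are decided by paths over chambers near~$\sigma$, so the
shift preserves their presence and their absence.

Duplicator maintains a safe solution~$x$ on the union of the
sets~$Z(\sigma)$, taken over the chambers of the pebbled vertices, such
that each pebbled vertex of~$G(b)$ is matched with its shift by~$x$. This
union is small because~$kD^*\le\lambda m$. Such a position is a partial
isomorphism, by the previous paragraph and because neither graph has
arcs between chambers that are not near each other.

When Spoiler lifts a pair, Duplicator restricts~$x$ to the union~$S$ for
the remaining pebbles. For each chamber~$\sigma$ she uses
Lemma~\ref{lem:safe} to choose a safe extension~$x^\sigma$ to~$S\cup
Z(\sigma)$, and she maps the vertices over~$\sigma$ by the shift
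by~$x^\sigma$. Together these maps form a bijection. If Spoiler picks a
vertex over~$\sigma$, she continues with~$x^\sigma$.
\end{proof}

\subsection{Soundness}

From now on,~$b$ is the vector given by Lemma~\ref{lem:random}. A
\emph{random triple}~$(\sigma,t,\xi)$ consists of a uniform chamber, a
vector~$t\sim\mu^d$, and tables with entries uniform in~$[0,1)$, all
chosen independently. The following lemma is the heart of the proof.

\begin{lemma}\label{lem:main}
Let~$F$ be a function from points to~$[-1,1]$ that is $L$-Lipschitz with
respect to~$\dist$ and satisfies~$\sum_{i=0}^{h-1}F(p+i/h)=0$ for
all~$p$. Then, for a random triple,
$\EE\bigl[F(p(\sigma,t,\xi))^2\bigr]<4\tau$.
\end{lemma}

\begin{proof}
Suppose that the expectation is at least~$4\tau$. We construct lists
that contradict the choice of~$b$.

Consider a triple~$(\sigma,t,\xi)$ and a full index~$i$. Let~$g_i$ be
the function obtained from $F(p(\sigma,t,\xi))$ by letting the
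table~$\xi_i$ vary while everything else stays fixed. This table enters
the point with coefficient~$1$, so~$g_i$ is an $L$-Lipschitz function on
the torus~$\TT^{\Sigma_{\sigma_i}}$. Adding~$1/h$ to all entries
of~$\xi_i$ rotates the point by~$1/h$, so~$g_i$ has mean zero. If the
set~$J(t)$ of full indices is non-empty, define for~$y\in\Lambda^2$
\[
\phi_y(\sigma,t,\xi)=\frac1{|J(t)|}\sum_{i\in J(t)}\
\sum_{\substack{a\in\Sigma_{\sigma_i}\\ \core_\sigma(a)=y}}w_a(g_i).
\]
These numbers are non-negative, and~$\sum_y\phi_y\le1$ by
Lemma~\ref{lem:share}. We first show that the full indices often favour
a common core.

\begin{claim}\label{cl:popular}
With probability at least~$3c$, the vector~$t$ is rich and
$\max_y\phi_y(\sigma,t,\xi)\ge c$.
\end{claim}

\begin{proof}
Fix~$\sigma$, a rich~$t$, and the tables whose indices are not full. As
a function of the remaining tables, $F(p(\sigma,t,\xi))$ is Lipschitz,
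and so differentiable almost everywhere. At a point of
differentiability, let~$\partial_{i,a}F$ be its derivative with respect
to~$\xi_i(a)$, and put
\[
\nu_y=\max_{i\in J(t)}\ \sum_{\substack{a\in\Sigma_{\sigma_i}\\
\core_\sigma(a)=y}}|\partial_{i,a}F| .
\]
Let the maximum be attained at~$i(y)$. Consider the direction whose
$(i,a)$ component is the sign of~$\partial_{i,a}F$
if~$i=i(\core_\sigma(a))$, and is zero otherwise. The derivative in this
direction is~$\sum_y\nu_y$. The labels in a tuple of~$\Omega_\sigma$
have a common core, so the tuple involves at most one non-zero
component. A move by~$\epsilon$ in this direction is thus an inner step
of cost at most~$\epsilon$. It follows that~$\sum_y\nu_y\le L$, and hence
\[
\frac1{|J(t)|}\sum_{i\in J(t)}\sum_aw_a(g_i)\,|\partial_{i,a}F|
\le\sum_y\phi_y\nu_y\le L\max_y\phi_y .
\]
Now average over~$\xi$. In the $i$th term we integrate over~$\xi_i$
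first, noting that~$w_a(g_i)$ does not depend on it.
Lemma~\ref{lem:share} gives
\[
L\cdot\EE_\xi\bigl[\max_y\phi_y\bigr]\ge
c_0\bigl(\EE_\xi\bigl[F(p(\sigma,t,\xi))^2\bigr]-\tau\bigr).
\]
The vectors~$t$ that are not rich contribute at most~$\tau$ to the
expectation of~$F^2$. So the random variable that equals~$\max_y\phi_y$
for rich~$t$, and~$0$ otherwise, has mean at least~$2c_0\tau/L=4c$. It
is at most~$1$, and the claim follows.
\end{proof}

Say that~$y$ \emph{survives} at~$(\sigma,\xi)$ if for every~$j\in[d]$
there is a rich~$t$ with~$t_j=0$ and~$\phi_y(\sigma,t,\xi)\ge c$. The
vector~$t$ may depend on~$j$, but~$y$ may not. The next claim is the
reason for our choice of~$\mu$.

\begin{claim}\label{cl:survive}
With probability at least~$2c$, some~$y$ survives at~$(\sigma,\xi)$.
\end{claim}

\begin{proof}
Fix~$(\sigma,\xi)$ at which nothing survives, and let~$A_y$ be the set
of rich~$t$ with $\phi_y(\sigma,t,\xi)\ge c$. For each~$y$ there is an
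index~$j=j(y)$ such that~$t_j\ge1$ throughout~$A_y$. Let~$A'_y$ be
obtained by lowering this coordinate by one in every member of~$A_y$.
Then
\[
\mu^d(A'_y)=K\mu^d(A_y).
\]

Let~$t'\in A'_y$ come from~$t\in A_y$. Whatever the tables are,
replacing~$t$ by~$t'$ is an inner step of cost at most~$1/N$. So for
each~$i\in J(t')$ the function~$g_i$ changes by at most~$L/N$ uniformly,
and by Lemma~\ref{lem:share} the inner sum in the definition of~$\phi_y$
changes by at most~$2L/N$. In addition, the index~$j$ may cease to be
full. Dropping one term lowers an average of at least~$N$ numbers
in~$[0,1]$ by at most~$1/N$. Therefore
\[
\phi_y(\sigma,t',\xi)\ge c-(2L+1)/N\ge c/2 .
\]
It follows that no~$t'$ lies in more than~$2/c$ of the sets~$A'_y$.
Hence~$\sum_y\mu^d(A_y)\le2/(cK)\le c$. Thus the pairs at which nothing
survives account for at most~$c$ of the probability in
Claim~\ref{cl:popular}.
\end{proof}

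Choose a random table~$\xi_u:\Sigma_u\to[0,1)$ for every cell~$u$,
independently, and put $\xi^\sigma=(\xi_{\sigma_1},\ldots,\xi_{\sigma_d})$.
By Claim~\ref{cl:survive} we can fix these tables so that some core
survives at~$(\sigma,\xi^\sigma)$ for at least a fraction~$2c$ of the
chambers. For~$e\in\{1,2\}$, $x\in\Lambda$ and rich~$t$, let
\[
\psi_{e,x}(\sigma,t)=\sum_{y:\,y_e=x}\phi_y(\sigma,t,\xi^\sigma)
=\frac1{|J(t)|}\sum_{i\in J(t)}\
\sum_{\substack{a\in\Sigma_{\sigma_i}\\ a(\sigma_e)=x}}w_a(g_i).
\]
For~$j\ne e$, let~$M_{e,j}(\sigma)$ be the set of all~$x$ such
that~$\psi_{e,x}(\sigma',t)\ge c$ for some~$\sigma'$ in the $j$-panel
of~$\sigma$ and some rich~$t$ with~$t_j=0$. By definition it depends
only on the panel.

\begin{claim}\label{cl:short}
Each set~$M_{e,j}(\sigma)$ has at most~$\ell$ elements.
\end{claim}

\begin{proof}
Let~$\sigma'$ and~$t$ be as in the definition. For every~$i\ne j$, the
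chambers~$\sigma$ and~$\sigma'$ have the same cell of type~$i$, and so
the same table. This covers~$i=e$ and all full~$i$. Since~$t_j=0$, the
points over~$\sigma$ and~$\sigma'$ given by~$t$ and by any common choice
of the tables with~$i\ne j$ are joined by a panel step. So, for each
full~$i$, the functions~$g_i$ for~$\sigma$ and for~$\sigma'$ differ by at
most~$L/N$ uniformly. Lemma~\ref{lem:share} gives
$|\psi_{e,x}(\sigma,t)-\psi_{e,x}(\sigma',t)|\le2L/N\le c/2$.

Thus every~$x\in M_{e,j}(\sigma)$ satisfies~$\psi_{e,x}(\sigma,t)\ge
c/2$ for some~$t$. There are at most $(N+1)^d$ vectors~$t$, and each
admits at most~$2/c$ such values~$x$.
\end{proof}

Apply Lemma~\ref{lem:lists} to these sets, once for~$e=1$ and once
for~$e=2$. We obtain lists~$M(u)\subseteq\Lambda$ of size at
most~$\ell'$ for all~$u\in U$. If~$y$ survives at~$(\sigma,\xi^\sigma)$,
then~$y$ is the core of a label, so it solves the equation of~$\sigma$.
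Also~$y_e\in M_{e,j}(\sigma)$ for both~$e$ and all~$j\ne e$. Hence, for
at least a fraction~$2c-2\beta>\beta$ of the chambers, the equation has
a solution in~$M(\sigma_1)\times M(\sigma_2)$. This contradicts
Lemma~\ref{lem:random}, and Lemma~\ref{lem:main} is proved.
\end{proof}

\begin{lemma}\label{lem:sound}
Every set~$A$ that contains at least a fraction~$\delta$ of the vertices
of~$G(b)$ contains a closed directed walk of length~$h$.
\end{lemma}

\begin{proof}
Suppose not, and define
\[
F_0(p)=\max\Bigl\{0,\ 1-\frac2\eta\min_{v\in A}\dist(p,p(v))\Bigr\},
\qquad
F(p)=F_0(p)-\frac1h\sum_{i=0}^{h-1}F_0(p+i/h).
\]
The function~$F$ satisfies the hypotheses of Lemma~\ref{lem:main}. For
every~$p$, one of the numbers $F_0(p+i/h)$ is zero. Otherwise there
would be~$v_0,\ldots,v_{h-1}\in A$ with~$\dist(p(v_i),p+i/h)<\eta/2$,
and by the triangle inequality they would form a closed walk.
Therefore~$F(p(v))\ge1/h$ for all~$v\in A$.

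Take a random triple, round the entries of its tables down to multiples
of~$1/(dN)$, and add a uniform index~$\iota$. The result is a uniform
vertex~$v$, and~$\dist(p(\sigma,t,\xi),p(v))\le1/N$. With probability at
least~$\delta$ we have~$v\in A$, and
then~$F(p(\sigma,t,\xi))\ge1/h-L/N\ge1/(2h)$. So the expectation
of~$F^2$ is at least~$\delta/(4h^2)=4\tau$, which is impossible by
Lemma~\ref{lem:main}.
\end{proof}

Together, these lemmas give the gap from which our results follow.

\begin{theorem}\label{thm:gap}
For all~$h\ge2$, $0<\eta\le1/h^2$ and~$0<\delta<1$ there are~$\gamma>0$
and~$\Delta$ with the following property. For every sufficiently
large~$n$ there are loopless directed graphs~$G_0$ and~$G_1$, with~$n$
vertices and degrees at most~$\Delta$, such that:
\begin{enumerate}\itemsep=0pt
\item $G_0\Cequiv{k}G_1$ for all~$k\le\gamma n$;
\item $G_0$ has an $(h,\eta)$-winding;
\item every set of at least~$\delta n$ vertices of~$G_1$ contains a
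directed cycle of length~$h$.
\end{enumerate}
For~$h=2$ both arc relations are symmetric, so~$G_0$ and~$G_1$ are
undirected graphs.
\end{theorem}

\begin{proof}
Carry out the construction with~$\delta/2$ in place of~$\delta$, and
let~$n_s=\Theta(m)$ be the number of vertices for the parameter~$s$.
These numbers tend to infinity, and the ratios~$n_{s+1}/n_s$ are
bounded. Take the largest~$s$ with~$n_s\le\delta n/2$;
then~$m=\Omega(n)$. Let~$G_0$ and~$G_1$ consist of~$\lfloor
n/n_s\rfloor$ disjoint copies of~$G(0)$ and~$G(b)$, respectively, filled
up to~$n$ vertices with isolated ones.

Points~1 and~2 follow from Lemmas~\ref{lem:game} and~\ref{lem:complete}.
A set of at least~$\delta n$ vertices of~$G_1$ has density at
least~$\delta/2$ in some copy of~$G(b)$, so by Lemma~\ref{lem:sound} it
contains a closed walk of length~$h$. A closed walk of length~$j$
in~$G_0$, with~$1\le j<h$, would give~$1/h\le|j/h|<j\eta<1/h$. So there
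is none, and by point~1 there is none in~$G_1$ once~$\gamma n\ge h$.
Hence both graphs are loopless, and closed walks of length~$h$ are
cycles. Finally, $\dist(p+1/2,p')=\dist(p'+1/2,p)$, which gives the
symmetry for~$h=2$.
\end{proof}

\section{Colouring and Vertex Cover}

\subsection{Graphs}

For~$h=2$, a winding is a homomorphism to an odd cycle in disguise.

\begin{theorem}\label{thm:col}
For every odd~$l\ge3$ and every~$0<\delta<1$ there is~$\gamma>0$ such
that, for all sufficiently large~$n$, there are graphs~$G_0$ and~$G_1$
of bounded degree on~$n$ vertices with
\[
G_0\to O_l,\qquad\isd(G_1)<\delta,\qquad
G_0\Cequiv{\lfloor\gamma n\rfloor}G_1 .
\]
\end{theorem}

\begin{proof}
Use Theorem~\ref{thm:gap} with~$h=2$ and~$\eta=1/(2l)$. Point~3 says
that~$\isd(G_1)<\delta$. View the winding~$\chi$ of~$G_0$ as a map
to~$[0,1)$, and give~$v$ the colour~$\lfloor l\chi(v)\rfloor\in\ZZ/l\ZZ$.
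Along an edge,~$l\chi$ changes modulo~$l$ by an amount strictly
between~$(l-1)/2$ and~$(l+1)/2$. So the colour changes by~$\pm(l-1)/2$.
As~$(l-1)/2$ is coprime to~$l$, these differences define a cycle of
length~$l$.
\end{proof}

Every non-bipartite graph contains an odd cycle, and~$G_1$ has chromatic
number greater than~$1/\delta$. So for any non-bipartite graph~$H$ and
any loopless graph~$H'$, the graphs that map to~$H$ and the graphs that
do not map to~$H'$ are not $C^k$-separable for any~$k=o(n)$. This
includes $3$-colouring against any constant number of colours.

We can now determine, up to a constant factor, the number of variables
needed for every density gap of vertex cover. The first case below is
the upper bound of Atserias and Dawar~\cite[Section~5.3]{AD}, which we
include for comparison.

\begin{theorem}\label{thm:vc}
Let~$0<\alpha\le\alpha'<1$, and put~$\mathscr C=\{G:\vcd(G)\le\alpha\}$
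and $\mathscr D=\{G:\vcd(G)>\alpha'\}$.
\begin{enumerate}\itemsep=0pt
\item If~$\alpha'\ge2\alpha$, the two classes are $C^2$-separable.
\item If~$\alpha'<2\alpha$ and the two classes are $C^k$-separable,
then~$k(n)=\Omega(n)$. This holds even for graphs whose degree is
bounded in terms of~$\alpha$ and~$\alpha'$.
\end{enumerate}
\end{theorem}

\begin{proof}
For~2, choose~$\rho$ with~$\alpha'<\rho<\min\{2\alpha,1\}$. Then choose
an odd~$l$ and a~$\delta>0$ with $\rho(l+1)/(2l)\le\alpha$
and~$\rho(1-\delta)>\alpha'$. Take the graphs of Theorem~\ref{thm:col}
on~$\lfloor\rho n\rfloor$ vertices, and fill both up to~$n$ vertices
with isolated ones. The cycle~$O_l$ has a vertex cover of
size~$(l+1)/2$. Averaging over its~$l$ rotations, we find one whose
preimage in~$G_0$ has at most~$\rho n(l+1)/(2l)\le\alpha n$ vertices,
and this preimage is a vertex cover. Every vertex cover of~$G_1$ has
more than~$(1-\delta)\lfloor\rho n\rfloor$ vertices, which
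exceeds~$\alpha'n$ for large~$n$.
\end{proof}

In particular, separating density at most~$1/2$ from density
above~$1-\epsilon$ takes linearly many variables.

\subsection{Hypergraphs and directed graphs}

Larger values of~$h$ give two further gaps; for the corresponding
$\NP$-hardness results see~\cite{KR,KM,OFVS}. We encode an $h$-uniform
hypergraph by a symmetric $h$-ary relation on its vertices.

\begin{theorem}\label{thm:hyper}
For every~$\epsilon>0$, each of the following pairs of classes is
$C^k$-separable only if~$k(n)=\Omega(n)$:
\begin{enumerate}\itemsep=0pt
\item for fixed~$h\ge2$, the $h$-uniform hypergraphs with a vertex cover
of density at most~$1/h+\epsilon$, and those with none of density at
most~$1-\epsilon$;
\item the directed graphs with a feedback vertex set of density at
most~$\epsilon$, and those with none of density at most~$1-\epsilon$.
\end{enumerate}
\end{theorem}

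\begin{proof}
We may assume~$\epsilon<1$. Take~$G_0$ and~$G_1$ from
Theorem~\ref{thm:gap}, with~$\delta=\epsilon$
and $\eta=\min\{\epsilon/2,1/h^2\}$. Along each arc of~$G_0$ the winding
advances by a positive amount less than~$1/h+\eta$. So every directed
cycle goes round the circle, and meets the preimage of every interval of
length~$1/h+\eta$. By averaging, one such preimage has at
most~$(1/h+\eta)n$ vertices. In~$G_1$, a set that meets all directed
cycles of length~$h$ has more than~$(1-\epsilon)n$ vertices.
Taking~$h\ge2/\epsilon$ proves~2. For~1, let the hyperedges be the
vertex sets of the directed cycles of length~$h$. A partial isomorphism
of the directed graphs is also one of these hypergraphs, so Duplicator's
strategy still wins.
\end{proof}

Since the terms of~$\FPC$ are invariant under~$\Cequiv{k}$ for
constant~$k$, we get the following.

\begin{corollary}
No term of~$\FPC$ approximates minimum vertex cover within a constant
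factor below~$2$ in graphs, or below~$h$ in $h$-uniform hypergraphs.
None approximates minimum directed feedback vertex set within any
constant factor.
\end{corollary}

\subsection{Sums of squares}

The consequence for the sum-of-squares, or Lasserre, hierarchy can be
read directly from the construction. A \emph{pseudo-expectation of
degree~$k$} for a set of real polynomials, called axioms, is a linear
functional~$\PE$ on the polynomials of degree at most~$k$ with the
following properties: $\PE1=1$; $\PE f^2\ge0$ whenever~$\deg f\le k/2$;
and~$\PE$ vanishes on the multiples of axioms in its domain.

The axioms for a homomorphism from~$G$ to~$O_l$
are~$Y_{v,i}^2-Y_{v,i}$ and~$\sum_iY_{v,i}-1$, together
with~$Y_{v,i}Y_{v',i'}$ whenever~$vv'$ is an edge of~$G$ and~$ii'$ is
not an edge of~$O_l$. The axioms for vertex cover are~$Y_v^2-Y_v$,
and~$(1-Y_v)(1-Y_{v'})$ for each edge~$vv'$.

\begin{theorem}\label{thm:sos}
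For every odd~$l\ge3$ and every~$0<\delta<1$ there are~$\gamma>0$ and,
for infinitely many~$n$, a graph~$G$ of bounded degree on~$n$ vertices
with~$\isd(G)<\delta$, such that:
\begin{enumerate}\itemsep=0pt
\item the axioms for a homomorphism from~$G$ to~$O_l$ have a
pseudo-expectation of degree~$\lfloor\gamma n\rfloor$;
\item the axioms for vertex cover have a pseudo-expectation of the same
degree with $\PE\sum_vY_v\le(l+1)n/(2l)$.
\end{enumerate}
Thus the integrality gap for vertex cover is at least~$2-\epsilon$ at
degree~$\Omega_\epsilon(n)$.
\end{theorem}

\begin{proof}
Let~$G=G(b)$, for~$h=2$ and~$\eta=1/(2l)$, and
let~$k=\lfloor\lambda m/(3D^*)\rfloor$. We follow the argument of
Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}. The real functions on
the $\FF_2$-vector space~$\Lambda^U$ have a basis of $\pm1$-valued
characters. If the set~$S$ of cells on which a character~$\zeta$ depends
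is small, let~$\PE\zeta$ be its average over the safe solutions on~$S$.
Otherwise let~$\PE\zeta=0$. Extend~$\PE$ linearly.

The safe solutions on a small set form an affine space, and by
Lemma~\ref{lem:safe} restriction preserves the uniform distribution on
them. So if a function depends only on a small set~$S$, then~$\PE$ gives
its average over the safe solutions on~$S$. On an affine space a
character is either constant or balanced. Among the characters that
depend on at most~$\lambda m/3$ cells, the
condition~$\PE(\zeta\zeta')\ne0$ is therefore an equivalence relation,
and $\PE(\zeta\zeta')=\PE(\zeta\zeta_0)\,\PE(\zeta'\zeta_0)$
whenever~$\zeta,\zeta',\zeta_0$ lie in one class. The
matrix~$(\PE(\zeta\zeta'))$ is thus block diagonal, with positive
semidefinite blocks of rank one. Hence~$\PE f^2\ge0$ on the span of
these characters.

For a vertex~$v=(\sigma,t,\xi,\iota)$ and~$x\in\Lambda^U$, define
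\[
\chi_v(x)=\sum_{i=1}^d\frac{t_i}N\,\xi_i(x|_{W(\sigma_i)})\bmod1
\]
if all these restrictions are labels, and~$\chi_v(x)=0$ otherwise.
If~$x$ is a solution on~$Z(\sigma)$, then on~$v$ and its neighbours this
is the winding of Lemma~\ref{lem:complete} composed with the shift
by~$x$. Substitute for~$Y_{v,i}$ the indicator function of~$\lfloor
l\chi_v(x)\rfloor=i$, with~$O_l$ labelled as in the proof of
Theorem~\ref{thm:col}. The product of an axiom and a monomial, of total
degree at most~$k$, involves at most~$k$ vertices. The union of their
sets~$Z(\sigma)$ is small, and the product vanishes at every solution on
it. A polynomial of degree at most~$k/2$ becomes a combination of
characters that depend on at most~$\lambda m/3$ cells. This proves~1.

For~2, let~$Y_v$ be the sum of the~$Y_{v,i}$ over a smallest vertex
cover of~$O_l$, and take the best of the~$l$ rotations of that cover.
\end{proof}

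\section{Conclusions}

The number of variables needed to approximate vertex cover jumps from
two to linear as soon as the ratio drops below~$2$, and approximate
colouring needs linearly many variables for every non-bipartite
template. These problems thus join \textsc{Max 3XOR} and \textsc{Max
3SAT} in having definability gaps that are optimal in both the ratio and
the order of growth.

The constant~$\gamma$ that our proof gives for the ratio~$2-\epsilon$ is
extremely small, and its true dependence on~$\epsilon$ remains to be
found. The method also relies on the fact that an independent set must
respect every edge, since this is what yields a Lipschitz function. It
does not apply as it stands to problems in which some constraints may be
violated. The first case to settle is \textsc{Max Cut}: does every ratio
better than the Goemans--Williamson constant need linearly many
variables, or do~$o(n)$ suffice for some such ratio?

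\begin{thebibliography}{99}\itemsep=0pt\small

\bibitem{ABS} S.~Arora, B.~Barak and D.~Steurer. Subexponential
algorithms for unique games and related problems. \emph{J. ACM} 62(5),
2015.

\bibitem{ABD} A.~Atserias, A.~Bulatov and A.~Dawar. Affine systems of
equations and counting infinitary logic. \emph{Theoret. Comput. Sci.}
410, 2009.

\bibitem{ADa} A.~Atserias and V.~Dalmau. Promise constraint satisfaction
and width. In \emph{Proc. SODA}, 2022.

\bibitem{AD} A.~Atserias and A.~Dawar. Definable inapproximability: new
challenges for Duplicator. \emph{J. Logic Comput.} 29(8):1185--1210,
2019. arXiv:1806.11307.

\bibitem{Aus} T.~Austin. On the failure of concentration for the
$\ell^\infty$-ball. \emph{Israel J. Math.} 211, 2016.

\bibitem{CFI} J.-Y.~Cai, M.~F\"urer and N.~Immerman. An optimal lower
bound on the number of variables for graph identification.
\emph{Combinatorica} 12, 1992.

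\bibitem{CZ} L.~Ciardo and S.~\v{Z}ivn\'y. The periodic structure of
local consistency. arXiv:2406.19685, 2024.

\bibitem{CGP} J.~Conneryd, Y.~Ghannane and S.~Pang. Lower bounds for CSP
hierarchies through ideal reduction. arXiv:2511.17272, 2025.

\bibitem{DM} A.~Dawar and B.~Moln\'ar. Undefinability of approximation
of 2-to-2 games. In \emph{Proc. CSL}, LIPIcs 326, 16:1--16:21, 2025.

\bibitem{DS} I.~Dinur and S.~Safra. On the hardness of approximating
minimum vertex cover. \emph{Ann. of Math.} 162, 2005.

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz. Cohomology of buildings and
their automorphism groups. \emph{Invent. Math.} 150, 2002.

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain. Property (T) for
noncommutative universal lattices. \emph{Invent. Math.} 179, 2010.

\bibitem{Fri} E.~Friedgut. Boolean functions with low average
sensitivity depend on few coordinates. \emph{Combinatorica} 18, 1998.

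\bibitem{Gri} D.~Grigoriev. Linear lower bound on degrees of
Positivstellensatz calculus proofs for the parity. \emph{Theoret.
Comput. Sci.} 259, 2001.

\bibitem{Has} J.~H{\aa}stad. Some optimal inapproximability results.
\emph{J. ACM} 48(4), 2001.

\bibitem{Hel} L.~Hella. Logical hierarchies in PTIME. \emph{Inform. and
Comput.} 129, 1996.

\bibitem{KM} Karthik C.~S. and D.~Minzer. Improved multilayered PCPs and
hypergraph vertex cover. arXiv:2609.06775, 2026.

\bibitem{KO} T.~Kaufman and I.~Oppenheim. Construction of new local
spectral high dimensional expanders. In \emph{Proc. STOC}, 2018.

\bibitem{KMS} S.~Khot, D.~Minzer and M.~Safra. Pseudorandom sets in
Grassmann graph have near-perfect expansion. \emph{Ann. of Math.} 198,
2023.

\bibitem{KR} S.~Khot and O.~Regev. Vertex cover might be hard to
approximate to within $2-\varepsilon$. \emph{J. Comput. System Sci.} 74,
2008.

\bibitem{OUG} OpenAI. The Unique Games Theorem. Preprint,
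\texttt{github.com/openai/math}, September 2026.

\bibitem{OVC} OpenAI. The factor-two hardness threshold for vertex
cover. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{OCol} OpenAI. Hardness of finding large independent sets in
three-colorable graphs. Preprint, \texttt{github.com/openai/math},
September 2026.

\bibitem{OFVS} OpenAI. Constant-factor hardness of directed feedback
vertex set. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{Ott} M.~Otto. \emph{Bounded Variable Logics and Counting}.
Lecture Notes in Logic 9, Springer, 1997.

\bibitem{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for
certain $k$-CSPs. In \emph{Proc. FOCS}, 2008.

\bibitem{TF} J.~Tucker-Foltz. Inapproximability of unique games in
fixed-point logic with counting. In \emph{Proc. LICS}, 2021.
arXiv:2104.04566.

\bibitem{Tul} M.~Tulsiani. CSP gaps and reductions in the Lasserre
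hierarchy. In \emph{Proc. STOC}, 2009.

\end{thebibliography}

\end{document}
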